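\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=160mm,top=30mm,bottom=30mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\area}{\mathsf a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Singular limits of the subelliptic Allen--Cahn equation\\ and closed minimal hypersurfaces in contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary Allen--Cahn equation driven by the sub-Laplacian of a contact manifold with a compatible metric. This class contains the Heisenberg groups, all strictly pseudoconvex pseudohermitian manifolds and all three-dimensional contact sub-Riemannian manifolds.

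We prove that solutions with bounded energy and bounded Morse index concentrate, with integer multiplicity, on a rectifiable hypersurface which is stationary for the horizontal area. Nothing is assumed at characteristic points. It follows that every closed manifold in the class contains a closed minimal hypersurface in this sense. Modica's inequality and the monotonicity formula are replaced by a curvature estimate obtained from contact flows.

The same idea answers De Giorgi's question for stable solutions in the first Heisenberg group: every bounded stable solution is either one-dimensional or strictly monotone along the center.
\end{abstract}

\section{Introduction}

Let $f$ be a bistable nonlinearity with zeroes $m_-<m_o<m_+$, whose primitive $W$ has wells of equal depth at $m_\pm$, as for $f(u)=2u(u^2-1)$. When $\ep\to0^+$, solutions of
$$u_t-\Delta u+\ep^{-2}f(u)=0$$
form interfaces moving by mean curvature, and equilibria concentrate on minimal hypersurfaces. For minimizers of the energy, the latter fact goes back to Modica and Mortola. For general critical points it is due to Hutchinson, Tonegawa \cite{ht}, who obtained in the limit a stationary varifold with integer multiplicity. Guaraco \cite{gu}, using the regularity theory of Tonegawa, Wickramasekera \cite{tw}, derived a new proof of the Almgren--Pitts theorem on the existence of closed minimal hypersurfaces.

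De Zan, Soravia \cite{ds} recently considered the subelliptic equation. For a regularized diffusion in step two Carnot groups, and assuming a comparison principle, they prove that the fronts move by horizontal mean curvature. Their method locates the two phases. It gives no information on the energy, and it does not see interfaces with the same phase on both sides. On the variational side, the $\Gamma$-convergence theorem of Monti, Serra Cassano \cite{msc} describes minimizers. To our knowledge, no analogue of \cite{ht} or \cite{gu} was available in a sub-Riemannian geometry.

In this paper we prove such results on a contact manifold $M$ of any dimension $2n+1\ge3$, for the equation
\begin{equation}\label{eq}
-\Delta_Hu+\ep^{-2}f(u)=0,
\end{equation}
with no regularization of the sub-Laplacian $\Delta_H$. We consider two problems, both under an energy bound.

\medskip\noindent\textbf{Case 1} (stable solutions). The energy is equally divided between its two terms and converges to the horizontal area of a minimal hypersurface, counted with integer multiplicity (Theorem \ref{thm1}).

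\medskip\noindent\textbf{Case 2} (bounded Morse index). The same conclusion holds, also across the points where stability is lost (Theorem \ref{thm2}). Applied to mountain pass solutions, it shows that \emph{every closed contact manifold with a compatible metric contains a closed minimal hypersurface} (Theorem \ref{thm3}).

\medskip
Minimal hypersurfaces are meant in the measure theoretic sense of Definition \ref{def}. They are rectifiable, have locally finite Riemannian area, and are stationary under all smooth deformations, including those that move characteristic points. We do not prove further regularity, and smoothness cannot be expected in general: Ritor\'e \cite{ri} constructed area minimizing surfaces in $\He^1$ that are only Lipschitz. We also do not treat the evolution equation, or critical points of unbounded index.

The proof in \cite{ht} rests on a Modica type gradient bound and on the monotonicity formula, and we have neither. Moreover the first variation of the energy involves the vertical derivative of $u$, which the energy does not control. The key observation is that the second variation along a compactly supported \emph{contact} vector field is bounded by the energy alone. This yields a curvature estimate for the level sets that is valid across characteristic points, and then a bound on the vertical derivative.

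A third result concerns the transition layer itself. Birindelli, Lanconelli \cite{bl} found in the Heisenberg group a solution which is monotone along the center, hence stable, but not one-dimensional. Ferrari, Valdinoci \cite{fv} and Birindelli, Ferrari, Valdinoci \cite{bfv} then studied stable solutions under additional growth conditions. We show, for any smooth $f$ and with no such condition, that in $\He^1$ vertical monotonicity is the only alternative to one-dimensional symmetry (Theorem \ref{thm4}).

Several ideas come from earlier work. The curvature estimate is a contact version of the inequality of Sternberg, Zumbrun \cite{sz}, which Tonegawa \cite{to} applied to singular limits. Right invariant fields with ordinary cutoffs appear in \cite{bfv}, and cutting off a translation by a domain variation is the method of Savin, Valdinoci \cite{sv}. The closest result to ours is by De Rosa, Pigati \cite{drp}, who use stability in place of monotonicity for uniformly elliptic anisotropic energies. Our density bound in dimension three follows the projection method of De Philippis, Pigati \cite{dp}, and the proof of integrality follows Allard \cite{al}. Among related sub-Riemannian results we mention the theory of $C^2$ minimal surfaces of Cheng, Hwang, Malchiodi, Yang \cite{chmy}, the existence of isoperimetric regions by Galli, Ritor\'e \cite{gr}, the proof of Pansu's conjecture announced by Chen, Kao, Lien \cite{ckl}, and the flat flows of Cesaroni, Novaga, Pozzi \cite{cnp}.

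Section 2 fixes the notation and describes the method. Sections 3 and 4 deal with the two cases, and Section 5 with entire solutions. The Appendix contains three known facts from measure theory.

\section{Preliminaries on contact manifolds and minimal hypersurfaces}

We assume that $f\in C^\infty(\R)$ is positive on $(m_-,m_o)\cup(m_+,\infty)$ and negative on $(-\infty,m_-)\cup(m_o,m_+)$, that $f'(m_\pm)>0>f'(m_o)$, and that $f=W'$ with $W(m_\pm)=0$. Let $q$ be the increasing solution of $\ddot q=f(q)$ joining $m_-$ to $m_+$, with $q(0)=m_o$, and put $\sigma=\int_{m_-}^{m_+}\sqrt{2W}$.

The Heisenberg group $\He^n$ has coordinates $(w,z)\in\R^{2n}\times\R$. With $J$ the standard complex structure, its left invariant fields are $T=\partial_z$ and $X^0_i=\partial_{w_i}+(Jw)_iT$. The dilations are $\delta_s(w,z)=(sw,s^2z)$, and $Q=2n+2$. For a smooth function $h$ set
$$V_h=hT-\tfrac12\sum_k(JX^0h)_kX_k^0.$$
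A direct computation gives
\begin{equation}\label{contact}
[X_i^0,V_h]=-\tfrac12\sum_kX_i^0(JX^0h)_k\,X_k^0,\qquad \dv V_h=(n+1)Th.
\end{equation}
Thus $V_h$ is a \emph{contact field}: its flow preserves the horizontal distribution. Every vector field is the sum of some $V_h$ and a horizontal field.

Let $M$ be a connected manifold of dimension $2n+1$, with a contact distribution $HM$, a smooth metric $g$ on $HM$ and a smooth volume $dx$. We assume that $g$ is \emph{compatible}: locally $HM=\ker\theta$ and $d\theta=g(\mathcal J\cdot,\cdot)$ on $HM$, where $\mathcal J$ is an isometry. This is automatic if $n=1$. We denote by $X_1,\dots,X_{2n}$ a local orthonormal frame, and write $Xu=(X_iu)_i$, $\nabla_Hu=\sum X_iu\,X_i$ and $\Delta_H=\dv\nabla_H$. The balls $B(x,s)$ and the Hausdorff measure $\cH_{cc}^{Q-1}$ refer to the Carnot--Carath\'eodory distance $d$. The measure $\cH^{2n}$ refers to a Riemannian metric extending $g$ with volume $dx$.

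The energy density and the second variation of a solution of \eqref{eq} are
$$e=\frac\ep2|Xu|^2+\frac{W(u)}\ep,\qquad \cQ(\phi)=\int\Big(\ep|X\phi|^2+\frac{f'(u)}\ep\phi^2\Big)dx.$$
The solution is \emph{stable} in an open set if $\cQ\ge0$ on Lipschitz functions compactly supported there. Its \emph{index} is the largest dimension of a space of test functions on which $\cQ$ is negative definite.

By Darboux's theorem and compatibility, each $x_0\in M$ is the origin of a chart in $\He^n$ in which $HM$ is the standard distribution and $g$ is standard at the origin. The $C^k$ bounds on $g$ and on the density of $dx$ are locally uniform in $x_0$. Composing with $\delta_s$, and dividing lengths by $s$ and volumes by $s^Q$, we get the \emph{chart of scale $s$} at $x_0$. There $u$ solves \eqref{eq} with $\ep/s$ in place of $\ep$, the energy is multiplied by $s^{1-Q}$, and stability is preserved. As $s\to0$ the structure converges smoothly to that of $\He^n$. The constants in Lemmas \ref{lemvar}, \ref{lemcurv} and \ref{lemdens} depend only on $f$ and on $C^k$ bounds in a chart, so they are the same at all small scales.

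Bounded solutions are smooth, with uniform $C^k$ bounds in the charts of scale $\ep$, by the subelliptic estimates \cite{rs}. In particular, locally,
\begin{equation}\label{grad}
\ep|Xu|\le C,\qquad \ep e\le C.
\end{equation}
By the strong maximum principle \cite{bo}, a solution with values in $[m_-,m_+]$ is either one of the constants $m_\pm$ or never takes these values. We may disregard the two constants, so that $e>0$.

\subsection{Minimal hypersurfaces}

Let $\Sigma\subset M$ be a countably $2n$-rectifiable Borel set with unit conormal $N$, and let $N_H=(N(X_i))_i$. Let $\vartheta:\Sigma\to\{1,2,\dots\}$ satisfy $\int_{\Sigma\cap K}\vartheta\,d\cH^{2n}<\infty$ for all compact $K\subset M$. The \emph{horizontal area} of $(\Sigma,\vartheta)$ is the measure $\area=\vartheta|N_H|\cH^{2n}\llcorner\Sigma$.

\begin{defin}\label{def}
The pair $(\Sigma,\vartheta)$ is a \emph{minimal hypersurface} if
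\begin{description}
\item[(i)] $N_H\ne0$ at $\cH^{2n}$-almost every point of $\Sigma$;
\item[(ii)] with $P=N/|N_H|$, for every compactly supported smooth vector field $V$,
\begin{equation}\label{stat}
\int\Big(\dv V-\sum_iP(X_i)\,P([X_i,V])\Big)d\area=0;
\end{equation}
\item[(iii)] $\cH_{cc}^{Q-1}(\spt\area\setminus\Sigma)=0$.
\end{description}
\end{defin}
The integral in \eqref{stat} is the derivative of the horizontal area along the flow of $V$. Where $\Sigma$ is smooth and noncharacteristic and $\vartheta$ is constant, \eqref{stat} says that the horizontal mean curvature vanishes. Condition (iii) says that $\Sigma$ is essentially a closed set.

\subsection{The method}

\begin{lem}\label{lemvar}
Let $u$ solve \eqref{eq} and let $V$ be a compactly supported smooth field. Then
\begin{equation}\label{first}
\int\Big(e\dv V-\ep\sum_iX_iu\,[X_i,V]u\Big)dx=0.
\end{equation}
In any coordinates, the fields $S_k=e\,\partial_k-\ep\,\partial_ku\,\nabla_Hu$ satisfy
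\begin{equation}\label{stress}
|\dv S_k|\le C(e+\ep|Xu||du|),
\end{equation}
whether the divergence refers to $dx$ or to the Lebesgue measure. If $V$ is a contact field, then
\begin{equation}\label{second}
|\cQ(Vu)|\le C_V\int_{\spt V}\Big(\ep|Xu|^2+\frac{|W(u)|}\ep\Big)dx.
\end{equation}
\end{lem}
\begin{proof}
The equation gives $\dv(\ep\,Vu\,\nabla_Hu)=Ve+\ep\sum_iX_iu\,[X_i,V]u$. This implies \eqref{first} and, for $V=\partial_k$, \eqref{stress}. Let $\Phi_t$ be the flow of $V$. Since $u$ is critical, $\cQ(Vu)$ is the second derivative at $t=0$ of the energy of $u\circ\Phi_t$. After a change of variables, this energy is
$$\int\Big(\frac\ep2\sum_i|(\Phi_{t*}X_i)u|^2+\frac{W(u)}\ep\Big)J_t\,dx,$$
where $J_t$ is a Jacobian. If $V$ is a contact field, $\Phi_{t*}X_i$ is a combination of $X_1,\dots,X_{2n}$ with coefficients smooth in $(t,x)$. Differentiating twice gives \eqref{second}.
\end{proof}

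We will analyze stable solutions in three steps.

\noindent1. \emph{Estimates}: from \eqref{second} we bound the curvature of the level sets and the vertical derivative, and we deduce that $u$ is close to a planar wave at most points.

\noindent2. \emph{Density}: projecting along a horizontal direction, we show that the energy cannot spread out.

\noindent3. \emph{Identification}: we prove that the limit is rectifiable and has integer multiplicity.

\section{The first asymptotic problem}

For a sequence of solutions $u_j$ with parameters $\ep_j\to0$ we put $\mu_j=e_j\,dx$, and we often omit the index $j$. We call an open set \emph{stable} if $u_j$ is stable in it for all large $j$.

\begin{thm}\label{thm1}
Let $u_j:M\to[m_-,m_+]$ solve \eqref{eq} with $\ep=\ep_j\to0$. Assume that the measures $\mu_j$ are locally bounded and that every point has a stable neighborhood. Then there is a minimal hypersurface $(\Sigma,\vartheta)$, possibly empty, such that along a subsequence
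\begin{equation}\label{conv}
\mu_j\rightharpoonup\mu=\sigma\area,\qquad \ep X_iu\,X_ku\,dx\rightharpoonup P(X_i)P(X_k)\mu,\qquad \frac\ep2|Xu|^2-\frac{W(u)}\ep\to0\ \text{ in }L^1_{loc}.
\end{equation}
Moreover, if $x\in\spt\mu$, $s$ is small and $B(x,4s)$ is stable, then
\begin{equation}\label{scaled}
\mu(B(x,2s))\ge cs^{Q-1},\qquad \int_{B(x,s)}|P|\,d\mu\le\frac Cs\,\mu(B(x,4s)).
\end{equation}
The constants and the admissible size of $s$ depend only on $f$ and on the local geometry of $M$.
\end{thm}

The statement is local, so we work in a chart. We denote by $B_r$ the Carnot--Carath\'eodory balls about its origin, and by $D_r$ Euclidean balls.

\medskip\emph{First step: estimates.} Put
$$G=\sqrt{e/\ep},\qquad p=\frac{du}G,\qquad p_H=\sum_ip(X_i)X_i,\qquad \cA^2=\sum_i\dist\big(d(X_iu),\R\,du\big)^2.$$
Then $|p_H|\le\sqrt2$. The quantity $\cA$ measures the derivative of $Xu$ along the level sets:
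\begin{equation}\label{tang}
|Z(X_iu)|\le|Z|\,\cA\qquad\text{for every vector $Z$ with }Zu=0.
\end{equation}
A change of frame or of coordinates changes $\cA+|Xu|$ by a bounded factor. We also put
$$\ell=\ep\cA^2+e\,(1+|p|^{3/2}),\qquad\text{so that}\qquad e+\ep|Xu|(|du|+\cA)\le C\ell.$$

\begin{lem}\label{lemcurv}
If $u$ is stable in $B_3$, then $\int_{B_2}\ell\,dx\le C\int_{B_3}e\,dx$. If $n\ge2$, we also have $\ep|du|^2\le C\ell$ pointwise.
\end{lem}
\begin{proof}
Let $\chi\in C_c^\infty(B_3)$ equal $1$ on $B_{5/2}$. Let $V_0,\dots,V_{2n}$ be the contact fields $V_h$ with $h=\chi,\chi w_1,\dots,\chi w_{2n}$. They form a frame on $B_{5/2}$. Put $v=(V_au)_a$. Almost everywhere,
$$|X_iv|^2-(X_i|v|)^2=\dist(X_iv,\R v)^2.$$
By stability and \eqref{second},
$$\ep\int\sum_i\dist(X_iv,\R v)^2\,dx=\sum_a\cQ(V_au)-\cQ(|v|)\le C\int_{B_3}e\,dx.$$
On $B_{5/2}$ the map $\iota(\omega)=(\omega(V_a))_a$ is an isomorphism with bounded inverse. We have $v=\iota(du)$ and, since $[X_i,V_a]$ is horizontal, $X_iv=\iota(dX_iu)+O(|Xu|)$. Hence
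\begin{equation}\label{curv}
\ep\int_{B_{5/2}}\cA^2dx\le C\int_{B_3}e\,dx.
\end{equation}

Let $n\ge2$. At a given point choose a unit horizontal vector $Z_1$ such that $Z_1$ and $Z_2=\mathcal JZ_1$ are both orthogonal to $\nabla_Hu$. Extend them with constant coefficients in the frame. By \eqref{tang}, $[Z_1,Z_2]u=O(\cA)$ at that point. As $[Z_1,Z_2]$ is uniformly transversal to $HM$, we get $|du|\le C(\cA+|Xu|)$. Together with \eqref{curv}, this proves the lemma for $n\ge2$.

Let $n=1$. Put
$$X_3=[X_1,X_2],\qquad \alpha=X_3u/G,\qquad b=(1+\alpha^2)^{1/2},\qquad Z=X_1u\,X_2-X_2u\,X_1.$$
Then $|p|\le Cb$, $Zu=0$ and $\dv Z=-G\alpha+O(G)$, while \eqref{tang} gives $ZG=O(G\cA)$. Applying \eqref{tang} to the vectors $X_iu\,X_3-X_3u\,X_i$, we find
$$Z(X_3u)=X_1u\,X_3X_2u-X_2u\,X_3X_1u+O(G|du|)=(X_3u)^2+O\big(|du|(\cA+G)\big).$$
Therefore $Z\alpha=G\alpha^2+O(b(\cA+G))$, and
$$\dv\big(G\alpha b^{-1/2}Z\big)=-\tfrac12G^2\alpha^4b^{-5/2}+O\big(Gb^{1/2}(\cA+G)\big).$$
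We integrate against $\zeta^2$, where $\zeta\in C_c^\infty(B_{5/2})$ equals $1$ on $B_2$. This gives
$$\int\zeta^2G^2b^{3/2}dx\le C\int_{B_{5/2}}(\cA+G)^2dx+C\int\zeta^2G^2b\,dx.$$
The last term is absorbed by Young's inequality, and \eqref{curv} concludes the proof.
\end{proof}

Passing to a subsequence, we may assume that $\mu_j\rightharpoonup\mu$ and $\lambda_j:=\ell_j\,dx\rightharpoonup\lambda$. For small $\eta>0$ we define the layer $L_j^\eta=\{m_-+\eta\le u_j\le m_+-\eta\}$.

\begin{lem}\label{lemwave}
(a) If $0\le\zeta\in C_c^\infty$, then $\limsup_j\int_{M\setminus L_j^\eta}\zeta\,d\mu_j\le C\eta\int\zeta\,d\mu$.

(b) There are Borel sets $\cG_j$ such that, for every compact $K$, we have $\mu_j(K\setminus\cG_j)\to0$ and the following holds. If $x_j\in K\cap\cG_j\cap L_j^\eta$, then in the charts of scale $\ep_j$ at $x_j$ a subsequence of $u_j$ converges smoothly on compact sets to $q(\nu\cdot w+c)$, for some unit vector $\nu$ and $c\in\R$.

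(c) $e-\ep|Xu|^2\to0$ in $L^1_{loc}$.
\end{lem}
\begin{proof}
(a) We argue as in \cite{ht}. Let $\beta$ be piecewise affine, with values $0,\eta,0,-\eta,0$ at the nodes $m_-,m_-+\eta,m_o,m_+-\eta,m_+$. Then $\beta f\ge0$. Outside the layer $\beta'=1$ and $\beta f\ge cW$, while inside it $|\beta'|\le C\eta$. Testing \eqref{eq} with $\ep\zeta\beta(u)$ gives
$$\int\zeta\big(\ep\beta'(u)|Xu|^2+\ep^{-1}\beta(u)f(u)\big)dx=O(\sqrt\ep),$$
and (a) follows.

(b) Let $R=|\log\ep|$, and let $\cG_j$ be the set where $\lambda_j(B(x,R\ep))\le\ep^{Q-3/2}$. By Vitali's lemma, $K\setminus\cG_j$ is covered by at most $C\ep^{3/2-Q}$ balls of radius $5R\ep$. By \eqref{grad}, $\mu_j(K\setminus\cG_j)\le CR^Q\ep^{1/2}\to0$.

A limit $U$ of the rescaled solutions is a stable solution of \eqref{eq} in $\He^n$ with $\ep=1$, and $U(0)\in(m_-,m_+)$. The quantities
$$\ep|Xu||Tu|,\qquad \ep|X_iu\,X_kX_lu-X_ku\,X_iX_lu|$$
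are at most $C\ell$. Their integrals are multiplied by $\ep^{2-Q}$ under the rescaling, so they vanish for $U$. The vanishing of the first gives $TU=0$, because $TU$ also vanishes in the interior of $\{X^0U=0\}$. Thus $U=U(w)$. The vanishing of the second shows that $\nabla U/|\nabla U|$ is locally constant where $\nabla U\neq0$. By unique continuation for the derivatives of $U$, it follows that $U$ depends on one variable $\nu\cdot w$.

Using slowly varying cutoffs in the other variables, we see that $U$ is a stable solution of $\ddot U=f(U)$ on the line. The constant $m_o$ is unstable. So is any nonconstant periodic solution, since its derivative has several zeroes. Hence $U$ is a translate of $q$, up to the sign of $\nu$.

(c) Since $\dot q^2=2W(q)$, part (b) shows that $\ep|Xu|^2/e\to1$ uniformly on $K\cap\cG_j\cap L_j^\eta$. We conclude by (a), letting $\eta\to0$.
\end{proof}

\emph{Second step: density.} The next lemma takes the place of the monotonicity formula.

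\begin{lem}\label{lemdens}
For every small $\eta>0$ there is $C_\eta$ such that, for concentric Euclidean balls with $r\le\eta^2$,
\begin{equation}\label{dens}
\mu(D_r)\le C\eta\,\lambda(\overline D_{2r})+C_\eta\,r^{-1}\lambda(\overline D_{2r})^{1+\frac1{2n}}.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lemwave}(c), it suffices to bound the integral of $\ep(X_iu)^2$ for each $i$, say $i=1$. Take coordinates $(x_1,x')$ in which $X_1=\partial_1$ everywhere and $X_2=\partial_2$ at the center. Let $\zeta\in C_c^\infty(D_{3r/2})$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $D_r$ and $|d\zeta|\le C/r$. For a function $\varphi$ put $\bar\varphi(x')=\int\zeta\varphi\,dx_1$. For a vector field we do the same with all components but the first. Let
$$a=\overline{\ep(X_1u)^2},\qquad \Lambda=\lambda(\overline D_{2r}).$$
The error terms $o(1)$ below refer to $j\to\infty$, with $r$ and $\eta$ fixed.

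Let $F$ be the projection of $\spt\zeta\cap L_j^\eta$ on the space of the variables $x'$. By \eqref{grad}, each line over $F$ contains a segment in $D_{2r}$ of length $c_\eta\ep$ on which $W(u)\ge c_\eta$. Using also Lemma \ref{lemwave}(a), we get
\begin{equation}\label{F}
|F|\le C_\eta\Lambda+o(1),\qquad \int_{F^c}a\,dx'\le C\eta\Lambda+o(1).
\end{equation}
It remains to estimate $\int_Fa$, and we may assume $|F|>0$.

Let $n\ge2$. For $k\ge2$, an integration by parts in $x_1$ gives
$$\partial_ka=\ep\int(\partial_1u\,\partial_k-\partial_ku\,\partial_1)(\zeta X_1u)\,dx_1.$$
By \eqref{tang} and the last statement of Lemma \ref{lemcurv}, $\|\nabla a\|_{L^1}\le C\Lambda/r+o(1)$. The Sobolev inequality yields $\int_Fa\le C|F|^{1/2n}\Lambda/r+o(1)$, which proves \eqref{dens}.

Let $n=1$, so that $x'=(x_2,x_3)$. By \eqref{stress},
$$\|\dv\bar S_k\|_{L^1}\le C\Lambda/r+o(1),\qquad k=2,3.$$
The last two components of $\nabla_Hu$ are $X_2u\,(1+O(r),O(r))$, and $\partial_2u=X_2u+O(r|du|)$. By Lemma \ref{lemwave}(c) it follows that, up to errors of $L^1$ norm at most $Cr\Lambda+o(1)$,
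$$\bar S_2=(a,0),\qquad \bar S_3=(\gamma,\bar e),\qquad\text{where }\|\gamma\|_{L^1}\le C\Lambda+o(1).$$
Let $F_2,F_3,\psi_2,\psi_3$ be given by Lemma \ref{lemacp}. Since $a\le2\bar e$, we obtain
\begin{align*}
\int_{F_2}a&\le\int\nabla\psi_2\cdot\bar S_2+C\frac r\eta\Lambda+o(1),\\
\frac12\int_{F_3}a&\le\int\nabla\psi_3\cdot\bar S_3+C(\eta+r)\Lambda+o(1).
\end{align*}
After an integration by parts, the two integrals on the right are at most $C_\eta|F|^{1/2}\Lambda/r+o(1)$. As $F\subset F_2\cup F_3$ and $r\le\eta^2$, \eqref{dens} follows from \eqref{F}.
\end{proof}

\emph{Third step: identification of the limit.} The covectors $p_j$ are locally bounded in $L^{3/2}(\mu_j)$. Along a subsequence, the images of $\mu_j$ under $x\mapsto(x,p_j(x))$ converge to $\mu\otimes\Upsilon_x$, where the $\Upsilon_x$ are probability measures. Integrals of continuous functions with linear growth in $p$ pass to the limit. By Lemma \ref{lemwave}(c), $|p_H|=1$ almost surely.

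\begin{lem}\label{lemrect}
There is a countably $2n$-rectifiable set $\Sigma$, with $N_H\ne0$ almost everywhere, such that $\mu=\Theta|N_H|\cH^{2n}\llcorner\Sigma$ for a positive function $\Theta$. Moreover, for $\mu$-almost every $x$,
\begin{equation}\label{young}
\int p(X_i)\,p\;d\Upsilon_x=P(X_i)\,P,\qquad i=1,\dots,2n.
\end{equation}
\end{lem}
\begin{proof}
For $\mu$-almost every center, the ratio $\lambda(\overline D_r)/\mu(\overline D_r)$ has a finite limit and $\liminf r^{-2n-1}\mu(D_r)>0$. The second fact implies $\liminf\mu(\overline D_{2r})/\mu(D_r)<\infty$. Hence there is $A>0$ such that $\lambda(\overline D_{2r})\le A\mu(D_r)$ along a sequence $r\to0$. Choosing $\eta$ in \eqref{dens} with $CA\eta\le1/2$, we get $\mu(D_r)\ge cr^{2n}$ along this sequence. So $\mu$ has positive upper $2n$-density almost everywhere.

Define the endomorphism $\Pi_x\xi=\int p(\xi)p_H\,d\Upsilon_x$. The measures $S_k\,dx$ converge to $(I-\Pi)\partial_k\,\mu$, and by \eqref{stress} the divergence of this limit is bounded by $C\lambda$. The range of $\Pi$ is horizontal. Its restriction to $HM$ is $\int p_H\otimes p_H\,d\Upsilon_x$, which is symmetric, nonnegative and of trace one. Thus $I-\Pi$ has rank at least $2n$, and Theorem \ref{adhr} shows that $\mu$ is $2n$-rectifiable.

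At $\mu$-almost every point $\lambda(\overline D_r)=O(r^{2n})$. Blowing up at such a point, which we also take to be a Lebesgue point of $\Pi$, we see that the constant vectors $(I-\Pi)\partial_k$, multiplied by the area measure of the tangent plane, are divergence free. They are therefore tangent to this plane, and $I-\Pi$ is singular.

It follows that $p_H=\pm\nu$ almost surely, for a fixed unit horizontal vector $\nu$. Then $\Pi\xi=\omega(\xi)\nu$, where $\omega=\int g(p_H,\nu)\,p\,d\Upsilon_x$ is a covector whose horizontal part is $\nu$. The range of $I-\Pi$ is $\ker\omega$, so $\ker\omega$ is the tangent plane. This gives $N_H\ne0$, $\omega=\pm P$ and \eqref{young}.
\end{proof}

\begin{lem}\label{lemint}
The ratio $\Theta/\sigma$ is an integer at $\mu$-almost every point.
\end{lem}
\begin{proof}
Fix a point where $\mu$ has a tangent plane, $\lambda(\overline D_r)=O(r^{2n})$, and $\Pi$ has a Lebesgue point. Rotate the frame so that $P(X_1)=1$ there. Take coordinates centered at the point with $X_1=\partial_1$, such that at the origin $dx_1=P$ and the density of $dx$ is one. The blow-up of $\mu$ is then $\Theta$ times the Lebesgue measure on $\{x_1=0\}$, where $\Theta$ now denotes the value at the point.

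Fix a small $\eta>0$ and a cutoff $\chi\in C_c^\infty(-1,1)$, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put $p'=(p(X_i))_{i\ge2}$. Let $K_j=(-r_j,r_j)^{2n+1}$ and
$$m_j(y)=\int\chi(x_1/r_j)\,e_j(x_1,r_jy)\,dx_1,\qquad y\in(-1,1)^{2n}.$$
If $r_j\to0$ slowly enough, then $\ep_j/r_j\to0$, $m_j\rightharpoonup\Theta$, and
\begin{equation}\label{slow}
\lambda_j(K_j)\le Cr_j^{2n},\qquad \int_{K_j}|p'|^2d\mu_j=o(r_j^{2n}).
\end{equation}
By Lemma \ref{lemwave} we can also arrange that, for some $\tau_j\to0$, the set
$$\cG_j'=\cG_j\cap L_j^\eta\cap\{|p'|\le\tau_j\}\cap\{|x_1|\le r_j/4\}$$
satisfies $\mu_j(K_j\setminus\cG_j')\le C\eta\,r_j^{2n}$ for large $j$, with $C$ independent of $\eta$.

For $k,l\ge2$, the $l$-th component of $S_k$ is $e\,\delta_{kl}+O(e|p||p'|)$. By H\"older's inequality, \eqref{slow} and the boundedness of $p'$, the integral of $e|p||p'|$ on $K_j$ is $o(r_j^{2n})$. Integrating $\dv(\chi S_k)$ in $x_1$ and using \eqref{stress}, we thus obtain
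$$\nabla m_j=\dv\mathsf F_j+\mathsf g_j,\qquad \|\mathsf F_j\|_{L^1}\to0,\qquad \|\mathsf g_j\|_{L^1}\le C.$$
By Lemma \ref{allard}, $m_j\to\Theta$ in $L^1_{loc}$. By Chebyshev's inequality we can choose $y_j$ such that $m_j(y_j)\to\Theta$ and the points outside $\cG_j'$ contribute at most $C\eta$ to $m_j(y_j)$.

Consider the line $x'=r_jy_j$, and those components of its intersection with $L_j^\eta$ which meet $\cG_j'$. By Lemma \ref{lemwave}(b) and the bound on $p'$, near any such component $u_j$ is close in $C^1$, at scale $\ep_j$, to $q(\pm x_1/\ep_j+c)$. Each component therefore contributes $\sigma_\eta+o(1)$ to $m_j(y_j)$, uniformly, where $\sigma_\eta=\int_{m_-+\eta}^{m_+-\eta}\sqrt{2W}$. The rest of the line contributes at most $C\eta$. So $\Theta$ lies within $C\eta$ of an integer multiple of $\sigma_\eta$. We conclude by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
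Put $\vartheta=\Theta/\sigma$. The limits \eqref{conv} follow from Lemmas \ref{lemwave}--\ref{lemint}. By \eqref{young}, $|P|\mu\le C\lambda$. Since $|P|\mu=\sigma\vartheta\cH^{2n}\llcorner\Sigma$, the Riemannian area is locally finite. Passing to the limit in \eqref{first} with \eqref{young} gives \eqref{stat}.

In the chart of scale $s$, the vertical component of $P$ is multiplied by $s$. The second inequality in \eqref{scaled} thus follows from Lemma \ref{lemcurv} in that chart.

For the first inequality put $\rho(x,s)=s^{1-Q}\mu(B(x,s))$, and let $B(x,4s)$ be stable. In the chart of scale $s$, cover $B_1$ by Euclidean balls of radius $\eta^2$ whose doubles have bounded overlap. Summing \eqref{dens} and using Lemma \ref{lemcurv}, we get
$$\rho(x,s)\le C\eta\,\rho(x,4s)+C_\eta\,\rho(x,4s)^{1+\frac1{2n}}.$$
Fix $\eta$ small. There is then $c_0>0$ such that, if $B(y,s)$ is stable and $\rho(y,s)\le c_0$, we have $\rho(y,4^{-k}s)\le16^{-k}c_0$ for all $k$.

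If $\rho(x,2s)\le2^{1-Q}c_0$, this applies to every $y\in B(x,s)$. Covering $B(x,s)$ by $C4^{kQ}$ balls of radius $4^{-k}s$, we find $\mu(B(x,s))=0$. This proves \eqref{scaled}. Finally, the lower bound and Vitali's lemma give locally $\cH_{cc}^{Q-1}\llcorner\spt\mu\le C\mu$, whence (iii) of Definition \ref{def}.
\end{proof}

\section{The second asymptotic problem}

We now allow unstable solutions. The new point is to rule out concentration of the energy, and of the Riemannian area, where stability fails.

\begin{thm}\label{thm2}
Let $u_j:M\to[m_-,m_+]$ solve \eqref{eq} with $\ep=\ep_j\to0$. Assume that the measures $\mu_j$ are locally bounded and that the indices are bounded. Then \eqref{conv} holds along a subsequence, for a minimal hypersurface $(\Sigma,\vartheta)$ in $M$, possibly empty.
\end{thm}
\begin{proof}
Let $k$ bound the indices. Along a subsequence, $\mu_j\rightharpoonup\mu$, and each ball of a countable base is either stable or such that $u_j$ is unstable in it for all large $j$. There cannot be $k+1$ disjoint balls of the second kind. Hence the set $\mathcal S$ of points with no stable neighborhood has at most $k$ elements, and Theorem \ref{thm1} applies in $M\setminus\mathcal S$. Fix $x_0\in\mathcal S$ and a chart centered at $x_0$.

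\emph{First step: there is no atom at $x_0$.} For $V=V_h$, the integrand of \eqref{first} is $e$ times a function of $x$ and $p_H$ only. Let $\nu\in\R^{2n}$ be the vector of components of $p_H$, in a frame which agrees with $X^0$ at the origin, and write $X^0_\nu=\sum\nu_iX_i^0$. By \eqref{contact}, this function equals
\begin{equation}\label{integrand}
(n+1)Th-\tfrac12X^0_\nu X^0_{J\nu}h+O\big(d(x,x_0)|(X^0)^2h|+|X^0h|+|h|\big),
\end{equation}
where $\nu$ is held fixed in the differentiation.

Take $h=z\,\chi\circ\delta_{1/s}$, where $\chi$ is a cutoff equal to $1$ near the origin. Then \eqref{integrand} is bounded uniformly in $s$. Where the cutoff equals $1$, it is $n+1-\frac12|\nu|^2+O(s)\ge\frac12$. Letting $j\to\infty$, we bound $\mu(\{x_0\})$ by a constant times the measure of an annulus of size $s$. Letting $s\to0$ gives $\mu(\{x_0\})=0$.

Therefore $\mu(\mathcal S)=0$, the limits \eqref{conv} hold in all of $M$, and \eqref{stat} holds for all compactly supported contact fields.

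\emph{Second step: the Riemannian area is finite near $x_0$.} For $\tau>0$ put
$$\zeta=\tau+\tfrac12|w|^2+iz,\qquad \Gamma(\zeta)=2\zeta^{1/2},\qquad h=\chi\operatorname{Im}\Gamma(\zeta).$$
Let $|\nu|=1$ and $\beta=X_\nu^0\zeta=w\cdot\nu+iJw\cdot\nu$. Then $X^0_{J\nu}\zeta=i\beta$, $X^0_\nu\beta=1$ and $|\beta|^2\le|w|^2\le2|\zeta|$. Where $\chi=1$, the first two terms of \eqref{integrand} add up to
$$\Big(n+\frac12\Big)\operatorname{Re}\Gamma'-\frac12\operatorname{Re}(\Gamma''\beta^2)\ge\Big(\frac3{2\sqrt2}-\frac12\Big)|\zeta|^{-1/2}\ge\frac12|\zeta|^{-1/2}.$$
Since $d(x,x_0)\le C|\zeta|^{1/2}$, the remainder is bounded uniformly in $\tau$. So is the whole of \eqref{integrand} on $\spt d\chi$. We use $V_h$ in \eqref{stat} and let $\tau\to0$. For a neighborhood $\mathcal U$ of $x_0$ we obtain
\begin{equation}\label{growth}
\int_{\mathcal U}\frac{d\mu(x)}{d(x,x_0)}<\infty.
\end{equation}

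Cover a punctured neighborhood of $x_0$ by balls $B(y_l,s_l)$ with $s_l=d(y_l,x_0)/10$, such that the balls $B(y_l,4s_l)$ have bounded overlap. Along a further subsequence all but finitely many of the latter are stable, for otherwise we would find $k+1$ disjoint unstable ones. Summing the second inequality in \eqref{scaled} over the stable balls and using \eqref{growth}, we see that $|P|$ is $\mu$-integrable near $x_0$.

\emph{Third step: stationarity.} It remains to prove \eqref{stat} for a horizontal field $V$ supported near $x_0$. Put $\chi_s=\chi\circ\delta_{1/s}$. The identity holds for $(1-\chi_s)V$. For $\chi_sV$ the integrand is bounded by $C(s^{-1}+|P|)$ and is supported in $B(x_0,Cs)$. Its integral tends to zero, by \eqref{growth} and the integrability of $|P|$.
\end{proof}

\begin{thm}\label{thm3}
Every closed contact manifold with a compatible metric and a smooth volume contains a minimal hypersurface of positive and finite horizontal area. It is the limit, in the sense of \eqref{conv}, of solutions of \eqref{eq} of index at most one.
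\end{thm}
\begin{proof}
We follow the scheme of \cite{gu}. Modify $f$ outside $[m_-,m_+]$, keeping its sign, so that it is affine and increasing near $\pm\infty$. The energy $E_\ep=\int e\,dx$ is defined on the Hilbert space of functions with $u,Xu\in L^2$, which embeds compactly in $L^r$ for some $r>2$. Hence $E_\ep$ is $C^2$ and coercive, satisfies the Palais--Smale condition, and has Fredholm Hessians. Let $c_\ep$ be the infimum of $\max E_\ep$ over the paths joining the constants $m_-$ and $m_+$.

Let $\varphi$ be a Morse function on $M$. Since $\dim M\ge3$, the image of $dx$ under $\varphi$ has a bounded density. Along the path $q((\varphi+t)/\ep)$, $t\in[-\infty,\infty]$, we have $e\le C\ep^{-1}\dot q^2$. This gives $c_\ep\le C$.

For a lower bound let $\Psi(u)=\int_{m_-}^u\sqrt{2W}$ on $[m_-,m_+]$, extended by constants. Every path contains a function $u$ for which $\Psi(u)$ has mean $\sigma/2$. By the Poincar\'e inequality \cite{je},
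$$\int|\Psi(u)-\sigma/2|\,dx\le C\int|X\Psi(u)|\,dx\le CE_\ep(u).$$
Also $\int W(u)\,dx\le\ep E_\ep(u)$. The sum of $|\Psi(u)-\sigma/2|$ and $W(u)$ is bounded below by a positive constant, so $c_\ep\ge c>0$ for $\ep\le1$.

By the mountain pass theorem with Morse index bound \cite[Chapter 10]{gh}, there is a critical point at level $c_\ep$ with index at most one. Testing the equation with $(u-m_+)^+$ and $(m_--u)^+$ shows that its values lie in $[m_-,m_+]$. Theorem \ref{thm2} applies, and $\sigma\area(M)=\lim c_{\ep_j}\in[c,C]$.
\end{proof}

\section{Entire solutions in the first Heisenberg group}

Lemma \ref{lemwave} describes the layer at most points. In dimension three, \eqref{second} also restricts its behavior at all the others. In this section $f$ is any smooth function and $\ep=1$.

\begin{thm}\label{thm4}
Let $u$ be a bounded stable solution of $\Delta_Hu=f(u)$ in $\He^1$. Then either $u$ depends only on $\nu\cdot w$ for some $\nu\in\R^2$, or $\partial_zu$ never vanishes.
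\end{thm}
The second alternative occurs by \cite{bl}. Conversely, every solution with $\partial_zu\ne0$ everywhere is stable, because $\partial_zu$ solves the linearized equation.

\begin{proof}
Let $h\in C_c^\infty(B_2)$ equal $1$ on $B_1$. For $R=4^k$ put $h_k=h\circ\delta_{1/R}$ and $\phi_k=V_{h_k}u$. We have $V_{h_k}=R^{-2}(\delta_R)_*V_h$. Rescaling \eqref{second}, and using \eqref{grad} and $Q=4$, we get
$$\cQ(\phi_k)\le CR^{-4}\int_{B_{2R}}\big(|Xu|^2+|W(u)|\big)dx\le C.$$
On $B_{4^k}$ we have $\phi_k=Tu$, which solves the linearized equation. This ball contains the support of $\phi_l$ for $l<k$, so the functions $\phi_k$ are mutually orthogonal for $\cQ$. The average $\psi_m=\frac1m\sum_{k=m+1}^{2m}\phi_k$ thus equals $Tu$ on $B_{4^m}$, and
$$\cQ(|\psi_m|)=\cQ(\psi_m)\le C/m.$$
Since $\cQ\ge0$, the Cauchy--Schwarz inequality gives, for every test function $\varphi$ and large $m$,
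$$|\cQ(|Tu|,\varphi)|^2=|\cQ(|\psi_m|,\varphi)|^2\le C\,\cQ(\varphi)/m\to0.$$
So $|Tu|$ is a nonnegative weak solution of the linearized equation. It is smooth by hypoellipticity, and by the strong maximum principle \cite{bo} it is positive or identically zero.

In the latter case $u=u(w)$. Using test functions $\varphi(w)\chi(z/L)$ with $L\to\infty$, we see that $u$ is a bounded stable solution of $\Delta u=f(u)$ in $\R^2$. Such solutions are one-dimensional \cite{bcn,da}.
\end{proof}

\appendix
\section{Appendix}

The results below are known. They enter only in Section 3.

\subsection{Measures with bounded divergence}

\begin{thm}[{\cite[Section 3]{adhr}}]\label{adhr}
Let $\mathsf M$ be a $d\times d$ matrix valued measure in an open subset of $\R^d$, whose row-wise divergence is a measure. Assume that $d\mathsf M/d|\mathsf M|$ has rank at least $k$ almost everywhere. Then the restriction of $|\mathsf M|$ to the set where its upper $k$-density is positive is concentrated on a countably $k$-rectifiable set and is absolutely continuous with respect to $\cH^k$.
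\end{thm}

The following form of Allard's strong constancy lemma \cite{al} is the one used in \cite{ddg}.

\begin{lem}\label{allard}
Let $m_j\ge0$ be bounded in $L^1$ of an open cube. Suppose that $\nabla m_j=\dv\mathsf F_j+\mathsf g_j$, with $\mathsf F_j\to0$ in $L^1$ and $\mathsf g_j$ bounded in $L^1$. Then $(m_j)$ is precompact in $L^1_{loc}$.
\end{lem}
\begin{proof}
After multiplying by a cutoff we may work in the whole space. Write $m_j=a_j+b_j$, with
$$a_j=(I-\Delta)^{-1}(m_j-\dv\mathsf g_j),\qquad b_j=-(I-\Delta)^{-1}\dv\dv\mathsf F_j.$$
The sequence $a_j$ is precompact in $L^1_{loc}$. The sequence $b_j$ tends to zero in the sense of distributions and, by the weak type estimate for singular integrals, in measure. Since $b_j^-\le|a_j|$, we get $b_j^-\to0$ in $L^1_{loc}$, and then $b_j\to0$ in $L^1_{loc}$.
\end{proof}

\subsection{Covering planar sets by strips}

This lemma is due to Alberti, Cs\"ornyei, Preiss \cite{acp}. We use coordinates $(x_2,x_3)$ in the plane.

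\begin{lem}\label{lemacp}
Let $F\subset\R^2$ be compact with $|F|>0$, and let $0<\eta\le1$. There are Borel sets $F_2,F_3$ covering $F$ and Lipschitz functions $\psi_2,\psi_3$ such that $|\psi_k|\le C_\eta|F|^{1/2}$ and, almost everywhere,
$$\nabla\psi_2=\mathbf 1_{F_2}\,(1,t_2),\quad |t_2|\le1/\eta,\qquad \nabla\psi_3=\mathbf 1_{F_3}\,(t_3,1),\quad |t_3|\le\eta.$$
\end{lem}
\begin{proof}
Rescaling $x_3$, we may take $\eta=1$. Cover $F$ by $m$ squares of side $t$ from a grid, with $mt^2\le2|F|$. Order their centers by $a\preceq b$ if $b_2-a_2\ge|b_3-a_3|$. Remove chains with more than $\sqrt m$ elements as long as possible, which happens at most $\sqrt m$ times. What remains splits into at most $\sqrt m$ antichains.

Each chain lies on a $1$-Lipschitz graph $x_3=\gamma_i(x_2)$, and its squares lie in the strip $|x_3-\gamma_i|\le t$. Rearrange the functions $\gamma_i$ pointwise in increasing order, and replace $\gamma_{i+1}$ inductively by $\max(\gamma_{i+1},\gamma_i+2t)$. The new strips do not overlap, and their union $F_3$ contains the old ones. Let $\psi_3$ be the sum of the truncations of $x_3-\gamma_i(x_2)$ to $[-t,t]$. The antichains lie on $1$-Lipschitz graphs over the other axis, and give $F_2$ and $\psi_2$ in the same way.
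\end{proof}

\end{document}
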